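\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Unitary TQFTs and Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper compares arbitrary unitary topological quantum field theories with those obtained by linearizing finite groupoids. In the latter, mapping class groups act through finite groups, while in dimension three there are theories whose mapping class group actions are universal for quantum computation. We show that the first behaviour is forced in every odd dimension $d\geq 7$: every mapping class group representation of every unitary TQFT has finite image. In dimension five the same holds for every finitely generated subgroup. In even dimensions $d \geq 4$, a much shorter argument shows that the representations are monomial. So three is the only dimension in which the image can contain a nonabelian free group. We do not assume that the theory extends to manifolds of higher codimension.
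\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper we ask how far a general topological quantum field theory (TQFT) can be from one built out of finite groupoids. Morton \cite{Morton} extended the groupoidification program of Baez and Dolan (see \cite{BHW}) to a 2-functor, which takes finite groupoids to 2-vector spaces and spans to 2-linear maps. Its purpose was to produce extended TQFTs from groupoids of gauge fields. One would like to know which features of these models are accidents of the construction, and which belong to every field theory. We treat this question for the representations of mapping class groups.

A simple example shows what to look for. Fix a finite group $G$ and a dimension $d$. A closed $(d-1)$-manifold $Y$ has an essentially finite groupoid of principal $G$-bundles, and the state space $Z_G(Y)$ consists of the functions on its isomorphism classes. A diffeomorphism of $Y$ permutes these classes. So the mapping class group
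\begin{equation}
\Gamma(Y)=\pi_0\Diff(Y),
\end{equation}
however complicated it may be, acts on $Z_G(Y)$ through a finite group.

When $d=3$ this is far from typical. The Reshetikhin--Turaev representations usually have infinite image \cite{Funar}, and are often dense in a projective unitary group \cite{LW}. The same projective images occur in the corresponding Turaev--Viro theories, which are unitary and have no anomaly.

The difference matters physically. The operators coming from $\Gamma(Y)$, and from the motions of excitations inside $Y$, are the gates which a topological quantum computer performs by moving things around. Density is what makes such a computer universal \cite{FLW}. In higher dimensions there are more manifolds, and there are extended excitations such as loops and membranes (see \cite{QW} for $d=4$). One might therefore hope for still richer representations.

We will see that the opposite happens. For a unitary TQFT $Z$ of any dimension $d\geq4$, we split $Z(Y)$ canonically into finitely many \emph{sectors}, which take the place of isomorphism classes of bundles. When $d$ is even, the sectors are lines, and so $\Gamma(Y)$ acts by permutation matrices with phases. This is the easy case. When $d$ is odd, a sector can have large dimension, and nothing in its definition distinguishes $d=5$ from $d=3$. Our main result, Theorem \ref{thm:main}, concerns this case:

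\begin{quote}
\emph{If $d\geq 7$ is odd, the image of $\Gamma(Y)$ in the unitary group of $Z(Y)$ is finite, for every $Z$ and every $Y$. If $d=5$, every finitely generated subgroup has finite image, and the whole image is finite up to a phase on each sector.}
\end{quote}

The proof has two parts. Write $d=2k+1$. A handlebody in $Y$ with handles of index at most $k$ determines a projection on a certain finite-dimensional Hilbert space. Two such projections fail to commute only because of crossings between $k$-dimensional cells, and each crossing determines an arc. For $k\geq2$ the arc can be unknotted, and the projections commute. So there are only finitely many of them, and this shows that $\Gamma(Y)$ acts on each sector through a finite group, up to phases. In the second part we show that the phases are roots of unity. We use surgery to make the low homotopy groups of the frame bundle of $Y$ finite, and then apply a theorem of Galatius and Randal-Williams \cite{GRW}.

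Several earlier results point in this direction. Lan, Kong and Wen \cite{LKW} and Johnson-Freyd \cite{JF} relate four-dimensional topological orders to finite gauge theories, and Johnson-Freyd and Yu \cite{JFY} study five-dimensional ones up to Morita equivalence. These works begin with a higher category of operators, which an ordinary TQFT does not come with. The principle that operators of low dimension commute and detect the others is taken from them. Reutter \cite{Reutter} and Reutter and Schommer-Pries \cite{RSP} show that semisimple theories of even dimension see only the stable diffeomorphism type of a closed manifold. Our use of surgery operators and of stabilization follows theirs, and ultimately that of Kreck \cite{Kreck99}. Bravyi and K\"onig \cite{BK} and Beverland et al.\ \cite{Bev} constrain locality-preserving gates by studying their effect on localized operators, and Section \ref{sec:sectors} uses the same idea. For once-extended theories in dimension three see \cite{BDSV,Lim}, and for general results on non-extended theories see \cite{Juhasz,MW}. We know of no earlier finiteness theorem for arbitrary unitary theories in any odd dimension above three.

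Section \ref{sec:tqft} recalls unitary TQFTs and their algebras of operators. Section \ref{sec:sectors} defines the sectors, and disposes of even dimensions. The two parts of the proof occupy Sections \ref{sec:expect} and \ref{sec:phases}. They are put together in Section \ref{sec:main}, where we also say what is left open. The facts from differential topology which we quote are stated in Appendix \ref{ax:background}.

\section{Unitary Field Theories}\label{sec:tqft}

Manifolds are smooth, compact and oriented, and corners are rounded without comment. Diffeomorphisms and embeddings of codimension zero preserve orientation. We write $n=d-1$ and $I=[0,1]$. If $W$ is a bordism from $Y$ to $Y'$, then $\overline{W}$ is its mirror image, a bordism from $Y'$ to $Y$.

\subsection{Definition}

We use the axioms of Atiyah \cite{Atiyah}.

\begin{definition}
A \textbf{unitary TQFT} of dimension $d$ is a symmetric monoidal functor $Z$ from closed $n$-manifolds and bordisms to finite-dimensional Hilbert spaces, with unitary structure isomorphisms, such that $Z(\overline{W})=Z(W)^{\dagger}$. It is \textbf{simple} if $\dim Z(S^n)=1$.
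\end{definition}

The cylinder identifies $Z(-Y)$ with the conjugate Hilbert space of $Z(Y)$. Mapping cylinders give a unitary representation $f\mapsto Z(f)$ of $\Gamma(Y)$ on $Z(Y)$.

Every unitary TQFT is a finite direct sum of simple ones \cite{DJ}. Indeed, $Z(S^n)$ is a commutative $C^*$-algebra acting on $Z(Y)$ for each connected $Y$, and its minimal projections cut out the summands.

\begin{lemma}\label{lem:sum}
Let $Z$ be simple. Then $Z(S^d)>0$, and
\begin{equation}
Z(W\# M)=\frac{Z(M)}{Z(S^d)}\,Z(W)
\end{equation}
for a connected bordism $W$ and a closed connected $d$-manifold $M$. For $0\leq j<n$, the number $\kappa_j=Z(S^{j+1}\times S^{n-j})/Z(S^d)$ is positive.
\end{lemma}
\begin{proof}
The vector $Z(D^d)$ is the unit of the algebra $Z(S^n)$. So it spans, and its squared norm $Z(S^d)$ is positive. The complement of a disc in $M$ gives a multiple of this vector, and capping it off shows that the multiple is $Z(M)/Z(S^d)$. Finally, $Z(S^{j+1}\times S^{n-j})$ is the squared norm of $Z(D^{j+1}\times S^{n-j})$. This vector is nonzero, since gluing on $S^j\times D^{n-j+1}$ gives $S^d$.
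\end{proof}

\subsection{Algebras of Operators}

For an $n$-manifold $U$, possibly with boundary, put
\begin{equation}
A(U)=Z(\partial(U\times I)).
\end{equation}
Whenever a copy of $U\times I$ lies inside a bordism, we can remove it and feed a vector $x\in A(U)$ into the new boundary. We call this \emph{inserting} $x$.

Inserting $x$ and $y$ into two copies stacked inside $U\times I$ defines an associative product $xy$, with unit $Z(U\times I)$. Conjugation, followed by the reflection of $I$, defines an involution $x\mapsto x^*$. The functional $\varepsilon(x)=\langle 1,x\rangle$ is a trace, and $\varepsilon(x^*y)=\langle x,y\rangle$. So $A(U)$ is a finite-dimensional $C^*$-algebra with a faithful trace. The following properties hold because the bordisms being compared are diffeomorphic.

\begin{itemize}
\item An embedding $e:U\to U'$ induces a unital $*$-homomorphism $\iota_e:A(U)\to A(U')$, functorially. It depends only on the isotopy class of $e$. Disjoint embeddings give homomorphisms with commuting images.
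\item If $Y$ is closed, then $A(Y)=\End Z(Y)$. For $U\subset Y$ we write $\cA(U)$ for the image of $A(U)$ in this algebra.
\item If a bordism $W$ contains a product $U\times I$ running from one end to the other, then $Z(W)$ intertwines the two actions of $A(U)$.
\item The mapping cylinder of a diffeomorphism $f$ of $U$ fixing the boundary gives a unitary $u_f\in A(U)$. The map $f \mapsto u_f$ is a homomorphism, it is compatible with extending $f$ by the identity, and conjugation by $u_f$ is $\iota_f$. For closed $U$ we have $u_f=Z(f)$.
\end{itemize}

\section{Sectors}\label{sec:sectors}

We now look for something in a general theory to play the part of the set of isomorphism classes of gauge fields. It will come from the operators which can be supported on a low-dimensional skeleton. Throughout this section, $Y$ is a closed $n$-manifold and $d\geq 4$.

\subsection{Commutants}

The first observation is a form of what is called Haag duality in algebraic quantum field theory.

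\begin{lemma}\label{lem:haag}
If a closed hypersurface divides $Y$ into $U$ and $V$, then $\cA(U)$ and $\cA(V)$ are each other's commutants in $\End Z(Y)$.
\end{lemma}
\begin{proof}
The manifolds $M_1=V$ and $M_2=-U$ have the same boundary. Put
\begin{equation}
L=\bigoplus_{a,b\in\{1,2\}}L_{ab},\qquad L_{ab}=Z(M_a\cup -M_b).
\end{equation}
Joining the copies of $-M_b$ and $M_b$ by $M_b\times I$ gives products $L_{ab}\otimes L_{bc}\to L_{ac}$. The involution and the faithful trace are defined as for $A(U)$, so $L$ is a finite-dimensional $C^*$-algebra. We have $L_{12}=Z(Y)$. On this space, left multiplication by $L_{11}$ is insertion on $V$, and right multiplication by $L_{22}$ is insertion on $U$.

Now for any projection $e$ in a direct sum $L$ of matrix algebras, $eLe$ and $(1-e)L(1-e)$ act on $eL(1-e)$ as each other's commutants. This can be checked in each matrix algebra separately.
\end{proof}

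A \emph{$j$-handlebody} will mean an $n$-manifold built from handles of index at most $j$. Choose a handle decomposition of $Y$, let $R_j$ be the union of the handles of index at most $j$, and put $\cA_j=\cA(R_j)$.

\begin{lemma}\label{lem:filtration}
The algebra $\cA_j$ contains $\cA(U)$ for every $j$-handlebody $U\subset Y$. It is independent of the decomposition and is normalized by $\Gamma(Y)$. Its commutant is $\cA_{n-1-j}$.
\end{lemma}
\begin{proof}
The complement of $R_j$ is an $(n-1-j)$-handlebody. By general position, $U$ can be moved off it and so into $R_j$. This proves the first claim, and the second follows. The last is Lemma \ref{lem:haag}, applied to $R_j$ and its complement.
\end{proof}

\subsection{The Sectors of a Manifold}

Let $k=\lfloor d/2\rfloor$. Since $k-1\leq n-k$, the algebra $\cA_{k-1}$ lies in its own commutant.

\begin{definition}
Write $\cO(Y)$ for the commutative algebra $\cA_{k-1}$. A \textbf{sector} of $Y$ is a minimal projection $p\in\cO(Y)$, or its range $pZ(Y)$.
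\end{definition}

So $Z(Y)$ is the orthogonal sum of its sectors, and $\Gamma(Y)$ permutes them.

\begin{example}
In the theory $Z_G$, a function of the bundles on $R_1$ can be inserted on $R_1$, where it acts by multiplication. A bundle on $Y$ is determined up to isomorphism by its restriction to $R_1$. So $\cA_1$ contains all multiplication operators, and these form a maximal commutative algebra. Since $k\geq2$, this algebra is $\cO(Y)$. The sectors are therefore the isomorphism classes in the groupoid of $G$-bundles.
\end{example}

In even dimensions this picture is completely general.

\begin{proposition}\label{prop:even}
If $d$ is even, every sector is one-dimensional.
\end{proposition}
\begin{proof}
Here $n-k=k-1$, so $\cO(Y)$ is its own commutant.
\end{proof}

When $d=2k+1$, the commutant of $\cO(Y)$ is $\cA_k$. So the operators on $k$-handlebodies give all the endomorphisms of each sector, and it is these which we must now understand.

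\section{Conditional Expectations}\label{sec:expect}

In this section and the next, $d=2k+1\geq5$, the theory $Z$ is simple, and $Y$ is a closed connected manifold of dimension $n=2k$. We fix a disc $D\subset Y$ and write $Y^{\circ}=Y\setminus\Int D$. It is important to work in the algebra $A(Y^{\circ})$, rather than in $\End Z(Y)$, because the disc supplies a base point to which all handlebodies can be tied.

\subsection{Expectations from Handlebodies}

\begin{definition}
A \textbf{based handlebody} is a submanifold $U\subset Y$ obtained from $D$ by attaching handles with indices between $1$ and $k$. It is \textbf{full} if $\pi_1(U)\to\pi_1(Y)$ is onto.
\end{definition}

For a based handlebody $U$, consider the homomorphism
\begin{equation}
\iota:A(Y\setminus\Int U)\to A(Y^{\circ}).
\end{equation}
Let $B_U$ be its image, and let $E_U$ be the orthogonal projection of $A(Y^{\circ})$ onto $B_U$. The inner product comes from a trace, so $E_U$ is a map of $B_U$-bimodules. It is the projection onto the range of the positive operator $T_U=\iota\iota^{\dagger}$, which has a geometric description.

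Let $L\subset Y\times I$ be the union of $D\times I$ with a complex attached to it. Let $X(L)$ be the complement of an open regular neighbourhood of $L$, and let $F(L)\subset\partial X(L)$ be the frontier of that neighbourhood. The double $\widehat{X}(L)$ of $X(L)$ along $F(L)$ is a bordism from the double of $Y^{\circ}$ to itself. It therefore gives an operator on $A(Y^{\circ})$. Stacking two such sets $L$ composes the operators.

\begin{lemma}\label{lem:double}
We have $T_U=Z(\widehat{X}(L))$, where $L=(D\times I)\cup(U\times\{\frac12\})$. If $U$ and $U'$ are based handlebodies with $U\cap U'=D$, then $E_UE_{U'}=E_{U\cup U'}$.
\end{lemma}
\begin{proof}
Put $V=Y\setminus\Int U$. The bordism defining $\iota$ is $Y^{\circ}\times[-1,1]$ with a flat cavity around $V\times\{0\}$. It is the double of its upper half along $(U\setminus D)\times\{0\}$. Composing it with its mirror image glues two of these halves along $V$. The result of that gluing is $Y^{\circ}\times[-1,1]$ slit along $(U\setminus D)\times\{0\}$, which is $X(L)$. This proves the first claim.

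The product $T_UT_{U'}$ is described by putting $U$ and $U'$ at different heights. If they meet only in $D$, we can move them to the same height. So $T_UT_{U'}=T_{U\cup U'}=T_{U'}T_U$. For commuting positive operators, the range projection of the product is the product of the range projections.
\end{proof}

\subsection{Commutation}

The next result is the one which fails in dimension three.

\begin{proposition}\label{prop:commute}
If $U$ and $U'$ are full based handlebodies, then $E_U$ and $E_{U'}$ commute. In particular, there are only finitely many algebras $B_U$ with $U$ full.
\end{proposition}
\begin{proof}
Write $U$ and $U'$ as regular neighbourhoods of $D\cup K$ and $D\cup K'$, where $K,K'\subset Y^{\circ}$ are complexes of dimension at most $k$. After an isotopy, which does not change the operators, $K$ and $K'$ meet in finitely many points $x_1,\dots,x_m$. These are transverse intersections in the interiors of $k$-cells. The two products of $T_U$ and $T_{U'}$ are the operators $Z(\widehat{X}(L_{\pm}))$, where
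\begin{equation}
L_{\pm}=(D\times I)\cup\bigl(K\times\{\tfrac12\mp\tfrac16\}\bigr)\cup\bigl(K'\times\{\tfrac12\pm\tfrac16\}\bigr).
\end{equation}
Add to $L_{\pm}$ the vertical arcs $\{x_i\}\times[\frac13,\frac23]$. Shrinking these arcs shows that, for either sign, the result has a regular neighbourhood isotopic to that of
\begin{equation}
L_0=(D\times I)\cup\bigl((K\cup K')\times\{\tfrac12\}\bigr).
\end{equation}
So $X(L_0)$ is obtained from $X(L_{\pm})$ by drilling out $m$ arcs with their ends on $F(L_{\pm})$.

We claim that these arcs are trivial. The set $L_{\pm}$ is connected, and has a spine of codimension at least $k+1\geq3$. It follows that $\pi_1X(L_{\pm})=\pi_1(Y)$, that $F(L_{\pm})$ is connected, and that $\pi_1F(L_{\pm})\to\pi_1(L_{\pm})$ is onto. Since $U$ is full, $\pi_1F(L_{\pm})\to\pi_1X(L_{\pm})$ is onto as well. Hence each arc is homotopic into $F(L_{\pm})$, keeping its ends fixed. As $d\geq5$, the homotopies can be replaced by disjoint embedded half-discs, which proves the claim.

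Drilling out a trivial arc forms a boundary connected sum with $D^2\times S^{d-2}$. Doubling, we get
\begin{equation}
\widehat{X}(L_0)\cong\widehat{X}(L_{\pm})\,\#\,m(S^2\times S^{d-2}),
\end{equation}
relative to the boundary. By Lemma \ref{lem:sum},
\begin{equation}
\kappa_1^m\,T_UT_{U'}=Z(\widehat{X}(L_0))=\kappa_1^m\,T_{U'}T_U,
\end{equation}
and $\kappa_1\neq0$. So $T_U$ and $T_{U'}$ commute, and hence so do their range projections. A commuting family of projections on a finite-dimensional space is finite.
\end{proof}

\subsection{The Identity Component}

A connected group can only act trivially on a finite set. To exploit this we need a full handlebody which remembers enough about $Y$. We obtain one by adding a summand $S^k\times S^k$ for each $k$-handle of $Y$, and using it as a label on that handle.

\begin{proposition}\label{prop:projective}
The identity component of the closure of $Z(\Gamma(Y))$ lies in $\cO(Y)$. Consequently a subgroup of finite index in $\Gamma(Y)$ acts by a scalar on each sector.
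\end{proposition}
\begin{proof}
Every class in $\Gamma(Y)$ has a representative fixing $D$. Let $G$ be the closure of the group of all $u_f$ in the unitary group of $A(Y^{\circ})$. It is a compact Lie group, which maps onto the closure of $Z(\Gamma(Y))$. So it is enough to show that any element $h$ of its Lie algebra acts on $Z(Y)$ by an element of $\cO(Y)$.

\emph{Step 1: a larger manifold.} Choose a handle decomposition of $Y$ whose only $0$-handle is $D$, and let $c_1,\dots,c_g$ be its $k$-handles. Form $Y'=Y\#g(S^k\times S^k)$ by replacing $D$ with
\begin{equation}
D'\cup a_1\cup b_1\cup\dots\cup a_g\cup b_g.
\end{equation}
Here $D'$ is a disc, and $a_i,b_i$ are $k$-handles attached along a standard Hopf link, in a small disc of $\partial D'$ which no other handle of index at most $k$ meets. The manifold $Y'$ contains $Y^{\circ}$. We use $D'$ as its base disc, and regard $h$ as an element of $A((Y')^{\circ})$.

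Let $t_i$ be the framed $k$-sphere formed by the core of $b_i$ and a disc in $D'$. A parallel copy $t_i'$ lies on the boundary of $D'\cup b_i$, and meets the attaching sphere of $a_i$ once. Slide $c_i$ over $a_i$ along a band which misses all the $t_j'$, and call the new handle $c_i'$. Such a band exists because the $t_j'$ together do not separate. The attaching sphere of $c_i'$ meets $t_i'$ once and misses the other $t_j'$.

Let $R$ be the union of the handles of $Y'$ of index less than $k$, and put
\begin{equation}
U=R\cup\bigcup_i(b_i\cup c_i'),\qquad U'=D'\cup\bigcup_i a_i.
\end{equation}
These are based handlebodies with $U\cap U'=D'$. The first is full, because $k\geq2$ and so $R$ contains all the $1$-handles. The complement $V$ of $U$ is a $k$-handlebody. The complement $R^*$ of $U\cup U'$ is a $(k-1)$-handlebody.

\emph{Step 2: $h$ commutes with $B_U$.} Diffeomorphisms supported in $Y^{\circ}$ permute the full based handlebodies of $Y'$. By Proposition \ref{prop:commute}, conjugation by $G$ permutes a finite set of subalgebras which includes $B_U$. So $[h,B_U]\subset B_U$. For $x\in B_U$, this gives
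\begin{equation}\label{eq:derivation}
[h,x]=E_U[h,x]=[E_Uh,x].
\end{equation}
Since $Y^{\circ}$ lies in the complement of $U'$, we have $h=E_{U'}h$. By Lemma \ref{lem:double},
\begin{equation}
E_Uh=E_UE_{U'}h=E_{U\cup U'}h,
\end{equation}
which lies in the image of $A(R^*)$. Now $R^*$ can be moved off $V$ inside $(Y')^{\circ}$, since $(k-1)+k<n$. So the image of $A(R^*)$ commutes with $B_U$, and (\ref{eq:derivation}) vanishes.

\emph{Step 3: back to $Y$.} Surgery on the spheres $t_i$ turns $Y'$ into $Y$, without disturbing $Y^{\circ}$. Let $C$ be the trace of this surgery. Its handles cancel the trivial $k$-handles which produce $Y'$ from $Y$, so $Z(C):Z(Y')\to Z(Y)$ is onto. The spheres lie inside $U$, so $C$ is a product over $V$ as well as over $Y^{\circ}$. Thus $Z(C)$ intertwines the actions of $h$ and of $A(V)$. It follows from Step 2 that $h$ commutes with $\cA(V)$ on $Z(Y)$.

By Lemma \ref{lem:haag}, $h$ acts by an element of $\cA(\check{U})$, where $\check{U}=Y\setminus\Int V$ is the result of the surgery on $U$. The surgery replaces each $b_i$ by a trivial $(k-1)$-handle with belt sphere $t_i'$, and this handle is cancelled by $c_i'$. So $\check{U}\cong R$ is a $(k-1)$-handlebody, and $\cA(\check{U})\subset\cO(Y)$ by Lemma \ref{lem:filtration}.
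\end{proof}

\section{Surgery and Phases}\label{sec:phases}

We have now reduced the problem to the phases by which diffeomorphisms act on a sector. In a gauge theory, a field on $Y$ becomes trivial on a subgroup of finite index in each homotopy group, and so it survives the surgeries which kill that subgroup. We show that sectors behave in the same way.

\subsection{Surgery Projections}

Let $\Fr(Y)$ be the bundle of stable oriented frames of $Y$, and fix $j$ with $1\leq j\leq k-1$. An element $\sigma\in\pi_j\Fr(Y)$ determines a framed $j$-sphere in $Y$, up to isotopy (see Section \ref{ax:handles}). We write this group multiplicatively. Let $(Y\times I)_{\sigma}$ be the result of surgery on $Y\times I$ along the sphere, placed at height $\frac12$, and put
\begin{equation}
\Omega_{\sigma}=\kappa_j^{-1}Z\bigl((Y\times I)_{\sigma}\bigr).
\end{equation}
This operator is obtained by an insertion on $S^j\times D^{n-j}$, so it lies in $\cO(Y)$. If $C_{\sigma}$ is the trace of surgery on $Y$ along $\sigma$, then
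\begin{equation}\label{eq:trace}
Z(C_{\sigma})^{\dagger}Z(C_{\sigma})=\kappa_j\Omega_{\sigma}.
\end{equation}

\begin{lemma}\label{lem:index}
For a sector $p$, the set $N_p=\{\sigma:\Omega_{\sigma}p=p\}$ is a subgroup of finite index in $\pi_j\Fr(Y)$, invariant under the action of $\pi_1\Fr(Y)$.
\end{lemma}
\begin{proof}
The operator $\Omega_{\sigma}$ depends only on the free homotopy class of $\sigma$, which gives the invariance. We also have
\begin{equation}
\Omega_1=1,\qquad\Omega_{\sigma^{-1}}=\Omega_{\sigma},\qquad\Omega_{\sigma\tau}\Omega_{\tau}=\Omega_{\sigma}\Omega_{\tau}.
\end{equation}
The first holds by Lemma \ref{lem:sum}, since a trivial surgery adds a summand $S^{j+1}\times S^{n-j}$. The second holds because reversing the sphere does not change the surgery. The third is a handle slide. Taking $\sigma=1$ shows that each $\Omega_{\tau}$ is idempotent, and so acts on the sector by $0$ or $1$. The relations also show that $N_p$ is a subgroup.

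Fix a standard framed $(j-1)$-sphere $S$ in a disc of $Y$, and let $Y^+$ be the result of surgery on it. Let $\Delta_{\sigma}\subset Y\times I$ be the connected sum of a standard framed $j$-disc bounded by $S\times\{1\}$ with a framed sphere representing $\sigma$. The exterior $W_{\sigma}$ of $\Delta_{\sigma}$ is a bordism from $Y$ to $Y^+$. The composite $\overline{W}_{\tau}\circ W_{\sigma}$ is obtained from a cylinder by surgery on the union of $\Delta_{\sigma}$ and the mirror image of $\Delta_{\tau}$. This sphere represents $\sigma\tau^{-1}$. So for a unit vector $v$ in the sector,
\begin{equation}
\langle Z(W_{\tau})v,Z(W_{\sigma})v\rangle=\kappa_j\langle v,\Omega_{\sigma\tau^{-1}}v\rangle.
\end{equation}
As $\sigma$ runs through representatives of the cosets of $N_p$, the vectors $Z(W_{\sigma})v$ are therefore nonzero and orthogonal. The index is at most $\dim Z(Y^+)$.
\end{proof}

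\subsection{Reduction to Finite Homotopy Groups}

A diffeomorphism fixing $p$ preserves $N_p$, but need not preserve any set of generators. Adding some trivial handles gets around this.

\begin{proposition}\label{prop:reduce}
Let $1\leq j\leq k-1$, and suppose that $\pi_i\Fr(Y)$ is finite for $i<j$. For each sector $p$ there are a closed connected $2k$-manifold $Y'$, with $\pi_i\Fr(Y')$ finite for $i\leq j$, and an injective linear map $J:pZ(Y)\to Z(Y')$, with the following property. For every $f\in\Gamma(Y)$ which fixes $p$, there is $f'\in\Gamma(Y')$ such that $JZ(f)=Z(f')J$.
\end{proposition}
\begin{proof}
The group $\pi_j\Fr(Y)$ is finitely generated. This is clear if $j=1$, and if $j\geq2$ it holds because $Y$ is compact with finite fundamental group. By Lemma \ref{lem:index}, $N_p$ has a finite list of generators $\sigma=(\sigma_1,\dots,\sigma_m)$.

Attach $2m$ handles of index $j+1$ to $Y\times I$, along these $m$ spheres and $m$ trivial ones. Call the resulting bordism $C=C(\sigma,1)$, and let $Y'$ be its outgoing end. Then $\pi_i\Fr(Y')=\pi_i\Fr(Y)$ for $i<j$, while $\pi_j\Fr(Y')=\pi_j\Fr(Y)/N_p$ is finite. By (\ref{eq:trace}), $Z(C)^{\dagger}Z(C)$ acts on the sector as $\kappa_j^{2m}$. So the restriction $J$ of $Z(C)$ to the sector is injective.

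We have $Z(f)\Omega_{\tau}Z(f)^{-1}=\Omega_{f_*\tau}$. So if $f$ fixes $p$, the list $f_*\sigma$ also generates $N_p$. Slide the trivial handles over the others until they represent $f_*\sigma$. Then slide the original handles over these until they become trivial. This gives diffeomorphisms
\begin{equation}
C(\sigma,1)\cong C(\sigma,f_*\sigma)\cong C(1,f_*\sigma)=C(f_*\sigma,1)
\end{equation}
which are the identity on $Y$. On the other hand, $f\times\mathrm{id}$ extends to a diffeomorphism from $C(\sigma,1)$ to $C(f_*\sigma,1)$. So $f$ extends to a diffeomorphism of $C$, and we take $f'$ to be its restriction to $Y'$.
\end{proof}

\subsection{Stabilization}

\begin{proposition}\label{prop:torsion}
If $\pi_i\Fr(Y)$ is finite for all $i\leq k-1$, then every element of $Z(\Gamma(Y))$ has finite order.
\end{proposition}
\begin{proof}
Factor the map classifying the tangent bundle as
\begin{equation}
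Y\longrightarrow B\overset{\theta}{\longrightarrow}BSO(2k),
\end{equation}
where the first map is $k$-connected and the fibre of $\theta$ has no homotopy in degrees $k$ and above. This fibre is connected, and its other homotopy groups are the finite groups $\pi_i\Fr(Y)$. So $\theta$ is a rational homology equivalence, and
\begin{equation}
\pi_1(MT\theta)\otimes\mathbb{Q}\cong H_{2k+1}(BSO(2k);\mathbb{Q})=0.
\end{equation}
Put $Y_g=Y\#g(S^k\times S^k)$, forming each sum inside the base disc. Let $\cM_g$ be the moduli space of $Y_g^{\circ}$ with its $\theta$-structure, as in Theorem \ref{thm:GRW}. That theorem shows that $\operatorname{colim}_gH_1(\cM_g;\mathbb{Z})$ is a torsion group.

The group $\pi_1\cM_g$ acts on $Z(Y_g)$, through the diffeomorphisms of $Y_g^{\circ}$ which preserve the $\theta$-structure up to homotopy. For $g=0$ its image in $\Gamma(Y)$ has finite index, since $Y^{\circ}$ has only finitely many homotopy classes of $\theta$-structures relative to its boundary. So it is enough to show that each element of $\pi_1\cM_0$ acts with finite order.

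\emph{The sectors are preserved.} Let $R\subset Y^{\circ}$ be the union of the handles of $Y$ of index less than $k$. We get $Y_g$ by adding $k$-handles only, so $\cO(Y_g)$ is the image of $A(R)$ for every $g$. Let $f$ come from $\pi_1\cM_g$, and compare the inclusion of $R$ with $f|_R$. The two embeddings induce homotopic $\theta$-structures on $R$. Since $Y_g\to B$ is $k$-connected and $R$ is a $(k-1)$-handlebody, their derivatives are homotopic as bundle maps to $TY_g$. So the embeddings are isotopic (Section \ref{ax:handles}), and $Z(f)$ commutes with $\cO(Y_g)$.

Fix a sector of $Y$, lift it to a minimal projection $p\in A(R)$, and put $H_g=pZ(Y_g)$. Attaching a trivial $k$-handle gives a bordism from $Y_g$ to $Y_{g+1}$, which is a product over $Y_g^{\circ}$. Its operator is injective, because the handle can be cancelled. So we get injections $H_g\to H_{g+1}$, equivariant for $\pi_1\cM_g$. In particular, each $H_g$ is nonzero, and is a sector of $Y_g$.

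\emph{The phases are roots of unity.} Let $\mu\subset U(1)$ be the group of all roots of unity. The quotient $U(1)/\mu$ is a rational vector space. By Proposition \ref{prop:projective}, some power of any $f\in\pi_1\cM_g$ acts on $H_g$ as a scalar. So all the eigenvalues of $f$ on $H_g$ have the same class $r_g(f)\in U(1)/\mu$. The function $r_g$ is a homomorphism, because its $(\dim H_g)$-th power is the class of the determinant. Since $H_g$ embeds in $H_{g+1}$, the restriction of $r_{g+1}$ to $\pi_1\cM_g$ is $r_g$.

The $r_g$ therefore define a homomorphism from a torsion group to a torsion-free one, and must be trivial. So $\pi_1\cM_0$ acts on every sector of $Y$ by unitary operators whose eigenvalues are roots of unity.
\end{proof}

\section{Main Theorem}\label{sec:main}

We now drop the assumptions that $Z$ is simple and $Y$ is connected, and collect the results.

\subsection{The Finiteness Theorem}

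\begin{theorem}\label{thm:main}
Let $Z$ be a unitary TQFT of dimension $d\geq4$, let $Y$ be a closed $(d-1)$-manifold, and let $\cG$ be the image of $\Gamma(Y)$ in the unitary group of $Z(Y)$. Then $\cG$ permutes the sectors, and its elements which are scalar on each sector form a subgroup of finite index. Moreover:
\begin{enumerate}
\item If $d$ is even, the sectors are lines.
\item If $d$ is odd, every finitely generated subgroup of $\cG$ is finite.
\item If $d$ is odd and $d\geq7$, then $\cG$ is finite. The same holds if $d=5$ and $Y$ is simply connected.
\end{enumerate}
\end{theorem}
\begin{proof}
For even $d$, everything follows from Proposition \ref{prop:even}. So let $d=2k+1$.

A subgroup of finite index in $\Gamma(Y)$ preserves each component of $Y$. The space $Z(Y)$ is the tensor product, over the components, of the direct sums of their state spaces in the simple summands of $Z$. The algebra $\cO(Y)$ decomposes in the same way. So we may assume that $Z$ is simple and $Y$ is connected. The first assertion is then Proposition \ref{prop:projective}.

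Next we show that $\cG$ is a torsion group, and is finite if $k\geq3$. Suppose first that $\pi_i\Fr(Y)$ is finite for all $i\leq k-1$. Then $\cG$ is torsion by Proposition \ref{prop:torsion}. If $k\geq3$ it is also finitely generated, by Theorem \ref{thm:BKK}. A finitely generated torsion group with an abelian subgroup of finite index is finite.

In general, we use downward induction on the least $j$ for which $\pi_j\Fr(Y)$ is infinite. For each sector $p$, Proposition \ref{prop:reduce} gives a manifold $Y'$ to which the inductive hypothesis applies. The group by which the stabilizer of $p$ acts on $pZ(Y)$ is a quotient of a subgroup of $Z(\Gamma(Y'))$. So it is torsion, and finite if $k\geq3$. The subgroup of $\cG$ fixing every sector embeds in the product of these groups, and has finite index. This completes the induction, and proves (2) and the first half of (3).

Finally, let $Y$ be a simply connected $4$-manifold. As in the proof of Proposition \ref{prop:torsion}, $Z(Y)$ embeds equivariantly in $Z(Y_2)$, where $Y_2=Y\#2(S^2\times S^2)$. Pseudo-isotopic diffeomorphisms define the same bordism, so Theorem \ref{thm:WK} shows that $Z(\Gamma(Y_2))$ is finitely generated. It is finite by (2), and hence so is $\cG$.
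\end{proof}

\subsection{Consequences and Limits}

The theorem also applies to a manifold $U$ with boundary, such as the exterior of a link of extended excitations. In this case the gates are the unitaries $u_f\in A(U)$.

\begin{corollary}
Let $Z$ be a unitary TQFT of dimension $d\geq4$, and let $U$ be a compact $(d-1)$-manifold. The group of all $u_f\in A(U)$ has an abelian subgroup of finite index, and is finite if $d\geq7$ is odd. In particular, it contains no nonabelian free group, and none of its subgroups has a dense image in $PU(m)$ for any $m\geq2$.
\end{corollary}
\begin{proof}
The algebra $A(U)$ acts faithfully on itself. Left multiplication by $u_f$ is the operator of the diffeomorphism of the closed manifold $\partial(U\times I)$ which is $f$ on one face and the identity elsewhere. So Theorem \ref{thm:main} applies.
\end{proof}

So in dimensions above three, no unitary TQFT gives a universal set of gates by diffeomorphisms alone. This includes every once-extended unitary theory, whether or not it is built from groupoids.

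\begin{remark}
Finiteness can fail in even dimensions. The manifold $\mathbb{CP}^4\sqcup-(\mathbb{CP}^2\times\mathbb{CP}^2)$ has signature $0$ and Pontryagin number $p_1^2=25-18=7$. By \cite{Neumann}, it is bordant to the mapping torus of some diffeomorphism $f$. For real $t$ there is a unitary TQFT with one-dimensional state spaces and partition function $\exp(2\pi i\,t\,p_1^2)$ \cite{Yonekura}. If $t$ is irrational, $Z(f)=\exp(14\pi it)$ has infinite order.
\end{remark}

\begin{remark}
One case is not settled here. If $d=5$ and $Y$ is not simply connected, we have not excluded that the phases on a sector form an infinite group of roots of unity. The difficulty is that $\Gamma(Y)$ may fail to be finitely generated in dimension four, even when $\pi_1(Y)$ is finite. We also make no claim about theories which are not unitary, or which need more tangential structure than an orientation.
\end{remark}

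\appendix

\section{Background from Differential Topology}\label{ax:background}

\subsection{Handles and Framed Spheres}\label{ax:handles}

We use three standard facts. For the third, see \cite[Chapter 1]{Wall}.

First, an $i$-handlebody and a $j$-handlebody in an $n$-manifold can be made disjoint by an isotopy if $i+j<n$. This is general position for their spines.

Second, two embeddings of a $(k-1)$-handlebody in a $2k$-manifold are isotopic if their derivatives are homotopic as bundle maps. By immersion theory they are regularly homotopic. A generic regular homotopy has no double points on the spine, since $2(k-1)+1<2k$.

Third, let $Y$ be connected of dimension at least $2k$, and let $1\leq j\leq k-1$. Isotopy classes of framed links of $j$-spheres in $Y$ correspond to lists of free homotopy classes of maps $S^j\to\Fr(Y)$. The constant map corresponds to the standard unknotted sphere, and a handle slide multiplies one class by another, or by its inverse. Surgery on such a link does not change $\pi_i\Fr(Y)$ for $i<j$. It divides $\pi_j\Fr(Y)$ by the smallest $\pi_1\Fr(Y)$-invariant subgroup containing the classes of the link.

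\subsection{Groups of Diffeomorphisms}

Let $\theta:B\to BSO(2k)$ be a map, and let $\gamma$ be the universal bundle. A \emph{$\theta$-structure} on a $2k$-manifold is a bundle map from its tangent bundle to $\theta^*\gamma$. The Thom spectrum of $-\theta^*\gamma$ is written $MT\theta$.

Let $Y^{\circ}$ be a connected $2k$-manifold bounded by a sphere, with a $\theta$-structure. Form $Y_g^{\circ}$ by adding $g$ summands $S^k\times S^k$ in collars, and extend the structure using a framing of each punctured summand. Take the space of $\theta$-structures on $Y_g^{\circ}$ with the given boundary value, and form its homotopy quotient by the diffeomorphisms fixing the boundary. Let $\cM_g$ be the component of the given structure. Extension by the identity gives maps $\cM_g\to\cM_{g+1}$.

\begin{theorem}[{Galatius and Randal-Williams \cite[Theorem 1.5]{GRW}}]\label{thm:GRW}
If $k\geq2$ and the map $Y^{\circ}\to B$ is $k$-connected, then
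\begin{equation}
\operatorname{colim}_gH_*(\cM_g;\mathbb{Z})\cong H_*(\Omega_0^{\infty}MT\theta;\mathbb{Z}).
\end{equation}
\end{theorem}

This statement is about the limit $g\to\infty$, and needs no hypothesis on the fundamental group. We use only degree one, where the right side is $\pi_1(MT\theta)$.

\begin{theorem}[Bustamante, Krannich and Kupers \cite{BKK}]\label{thm:BKK}
If $Y$ is a closed connected manifold of dimension $2k\geq6$ with finite fundamental group, then $\Gamma(Y)$ is finitely generated.
\end{theorem}

\begin{theorem}[Wall \cite{Wall64}, Kreck \cite{Kreck79}]\label{thm:WK}
If $Y$ is a closed simply connected $4$-manifold, then the group of pseudo-isotopy classes of diffeomorphisms of $Y\#2(S^2\times S^2)$ is the isometry group of its intersection form. In particular, it is finitely generated.
\end{theorem}

\end{document}
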